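\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}


\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\re}{{\mathbb R}}
\newcommand{\lo}{\rightarrow}
\newcommand{\black}{{\blacksquare}}
\newcommand{\diam}{{\rm diam}\,}
\newcommand{\mdim}{{\rm mdim}\,}
\newcommand{\ddim}{{\rm Ddim}\,}
\newcommand{\mesh}{{\rm mesh}\,}
\newcommand{\ord}{{\rm ord}}
\newcommand{\inte}{{\rm int}\,}

\begin{document}

\title{\bf Embedding amenable group actions\\ in shifts over dendrites}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
Let a countable amenable group $G$ act on a compact metric $X$ and let $k$ be an integer greater than
the dynamical dimension of the action. We show that $X$ embeds equivariantly in $(\D^{k+1})^G$, where $\D$
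is a superdendrite. The optimal target $(\D^k)^G$ is reached for all minimal actions, for all actions with the uniform
Rokhlin property (where dynamical dimension is mean dimension) and for all actions of groups of subexponential growth.
In particular, an action of an amenable group embeds in a cubical shift if and only if its dynamical dimension is finite.
\\
{\bf Math. Subj. Class.:} 37B05 (54F45)
\end{abstract}

\begin{section}{Introduction}
Our aim is the following result.

\begin{theorem}
\label{theorem-main}
Let a countable amenable group $G$ act on a compact metric $X$ and let $k$ be a natural number with $\ddim X<k$.

{\rm (i)} For almost every map $f:X\lo \D^{k+1}$ the induced map $f^G:X\lo (\D^{k+1})^G$ is an embedding.

{\rm (ii)} Assume that the action is minimal, or that it has small sections, or that $G$ has subexponential growth. Then
for almost every map $f:X\lo\D^k$ the induced map $f^G:X\lo(\D^k)^G$ is an embedding.
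\end{theorem}

Here $\D$ is a superdendrite, that is, a dendrite whose end-points are dense \cite{bowers,sternfeld}. We write
$f^G(x)=(f(gx))_{g\in G}$, and ``almost every'' refers to a residual set of maps. No action is assumed to be free.
The {\bf dynamical dimension}, introduced by Meyerovitch \cite{meyerovitch}, is
$$\ddim X=\sup_{\cal U}\ \inf_{\cal V}\ \sup_\mu\int(\ord_x{\cal V}-1)\,d\mu(x).$$
In this formula $\cal U$ runs over the finite open covers of $X$, $\cal V$ over the finite open refinements of $\cal U$ and $\mu$ over the invariant
probability measures, and $\ord_x\cal V$ is the number of elements of $\cal V$ containing $x$.
We say that the action has {\bf small sections} if for every $\epsilon>0$ there is an open set that meets every orbit and has
measure $<\epsilon$ for every invariant probability measure. An open set with $q$ disjoint translates has measure $\leq 1/q$, so
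infinite minimal systems and all their extensions have small sections.
Subexponential growth means that $|F^n|^{1/n}\lo 1$ for every finite non-empty $F\subset G$.

Levin \cite{levin-2} proved the conclusion of (ii) for minimal $\z$-actions with $\mdim X<k$.
Infinite minimal $\z$-systems have the uniform Rokhlin property, so his theorem is the case $G=\z$, $X$ minimal, of

\begin{corollary}
\label{cor-urp}
Let an action of a countable amenable group $G$ on a compact metric $X$ have the uniform Rokhlin property and let $\mdim X<k$.
Then $f^G$ is an embedding for almost every map $f:X\lo\D^k$.
\end{corollary}

Indeed, the uniform Rokhlin property gives $\mdim X=\ddim X$ \cite[Theorem 9.2]{meyerovitch}. The property asks for finitely many disjoint open towers
with arbitrarily invariant shapes whose complement has arbitrarily small measure, uniformly over the invariant measures. If $G$ is infinite, the bases of the towers
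together with a small neighborhood of the complement form a small section. If $G$ is finite, it has subexponential growth.

Dendrites are planar. Moreover, $\ddim$ is monotone under embeddings and equals $m$ for $([0,1]^m)^G$
\cite[Proposition 3.1 and Theorem 8.1]{meyerovitch}. Thus we also get

\begin{corollary}
\label{cor-cubes}
An action of a countable amenable group $G$ on a compact metric $X$ embeds in a cubical shift $([0,1]^m)^G$ for some $m$ if and only if $\ddim X<\infty$.
If $\ddim X<k$ one can take $m=2k+2$, and under the assumptions of {\rm (ii)} one can take $m=2k$.
\end{corollary}

The first assertion answers, for amenable groups, Meyerovitch's question whether $\ddim$ accounts for all obstructions to shift embeddability.
It was known for distal systems \cite{meyerovitch} and for $G=\z$, where Shi \cite{shi} showed that $\ddim X<m/2$ suffices.
The condition $\mdim X<m/2$ was shown to suffice for minimal $\z$-actions by Gutman and Tsukamoto \cite{gutman-tsukamoto} and for $\z^d$-actions with the marker property
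by Gutman, Qiao and Tsukamoto \cite{gqt}. For free actions of amenable groups having both the uniform Rokhlin property and comparison this is due to Naryshkin \cite{naryshkin}, with
a generic version by Gutman and Liu \cite{gutman-liu}. For even $m$, Corollary \ref{cor-urp} removes comparison from Naryshkin's theorem.
We do not recover the bound $m/2$ for odd $m$.

The inequality $\ddim X<k$ in (ii) cannot be relaxed to $\ddim X\leq k$. This follows from the minimal examples of \cite{lindenstrauss-tsukamoto}, and also from
the trivial action on a $k$-dimensional polyhedron that does not embed in $\re^{2k}$. By \cite{dranishnikov-levin}, $\ddim$ cannot be replaced by $\mdim$ in general, even for free $\z$-actions.
We do not know whether the extra factor in (i) can be dropped in the cases not covered by (ii).

For almost every $f$ the map $f^G$ is injective outside a set that is null for all invariant measures (compare the almost embeddings of \cite{meyerovitch}).
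To deal with this set we prove a weak form of dynamical comparison on spaces of arbitrary dimension, Theorem \ref{theorem-comparison}.
Comparison on zero-dimensional spaces is due to Downarowicz and Zhang \cite{downarowicz-zhang} for subexponential growth and to Glasner and Liu \cite{glasner-liu} for all amenable groups.
We follow the scheme of \cite{glasner-liu}: match most of the set, find many copies of the remainder, and absorb the remainder. Clopen matchings are not available to us.
We replace them by the deferred acceptance algorithm \cite{gale-shapley}, in its fractional form \cite{baiou-balinski} and with repeated rounds as in \cite{kavitha}, combined with
Kolmogorov's staggered grids, which are also the main tool of \cite{levin-1,levin-2}.
\end{section}

\begin{section}{Preliminaries}
Throughout, $G$ is a countable amenable group with identity $e$ acting on a non-empty compact metric $X$, and a map is a continuous function.
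For a Borel set $A$ let $\mu_*(A)$ and $\mu^*(A)$ be the infimum and the supremum of $\mu(A)$ over the invariant probability measures $\mu$.
We use three standard facts.

(M1) An open set $A$ with $\mu_*(A)>c$ contains a closed set with $\mu_*>c$. A closed set $B$ with $\mu^*(B)<c$ has a closed neighborhood with $\mu^*<c$.

(M2) Let $\phi$ be bounded and lower semicontinuous with $\int\phi\,d\mu>c$ for all invariant $\mu$. Then $\sum_{g\in F}\phi(gx)>c|F|$ for all $x$
and all sufficiently left invariant finite $F\subset G$. Such sets $F$ can be chosen symmetric \cite{namioka}.

(M3) Every invariant measure of a factor of $X$ lifts to an invariant measure of $X$.

The only property of $\D$ that we need is the following consequence of Sternfeld's theorem \cite[Theorem 2.1]{sternfeld}.

\begin{proposition}
\label{prop-dendrite}
{\rm (\cite[Proposition 2.2]{levin-2})}
For every map $f:X\lo\D$ and $\alpha>0$ there is $\beta>0$ with the following property. If $\cal C$ is a finite collection of disjoint closed sets with $\mesh{\cal C}<\beta$,
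then there is a map $\psi:X\lo \D$, $\alpha$-close to $f$, such that every non-empty element of $\cal C$ is a fiber of $\psi$.
\end{proposition}

The next proposition is the pointwise form of Kolmogorov-Ostrand covers from \cite{meyerovitch}.

\begin{proposition}
\label{prop-ostrand}
Let $\cal U$ be a finite open cover of $X$ and $J$ a finite set. There are finite collections ${\cal O}_j$, $j\in J$, each consisting of disjoint open sets and refining $\cal U$,
such that every $x\in X$ is covered by all but at most $\ord_x{\cal U}-1$ of them.
\end{proposition}
{\bf Proof.} Take a partition of unity $\{p_U\}$ subordinate to $\cal U$ and distinct primes $c_{U,j}$. Let ${\cal O}_j$ consist of the sets
$\{x: c_{U,j}p_U(x)>c_{V,j}p_V(x)\mbox{ for all }V\neq U\}$, $U\in\cal U$. If ${\cal O}_j$ misses $x$ then $c_{U,j}p_U(x)=c_{V,j}p_V(x)>0$ for some $U\neq V$.
For each such $j$ join one such pair $U,V$ by an edge. A cycle would give a multiplicative relation between distinct primes. So the edges form a forest on $\ord_x\cal U$ vertices.
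$\black$\\

A {\bf graph} $\Gamma$ is a finite indexed family of sets $\Gamma_i\subset X$ with labels $g_i\in G$, $i\in I$. Sets and labels may repeat.
We think of $s\in\Gamma_i$ as an edge from $g_i^{-1}s$ to $s$, and put
$$\deg_\Gamma(x)=|\{i: g_ix\in\Gamma_i\}|,\qquad \ord\,\Gamma=\max_s|\{i:s\in\Gamma_i\}|.$$
The graph is open, closed, or {\bf lies in} $A$ if every $\Gamma_i$ is open, closed, or contained in $A$, respectively. It is {\bf disjoint} if $\ord\,\Gamma\leq1$.
We write $\Delta\subset\Gamma$ if the indices and labels agree and $\Delta_i\subset \Gamma_i$ for all $i$. Interiors are taken index by index.
For an open $\Gamma$ the set $\{\deg_\Gamma\geq D\}$ is open. If it contains a closed set $B$, then by compactness there is a closed graph $\Delta\subset\Gamma$ with $\deg_{\inte\Delta}\geq D$ on $B$.

We write $NB\prec \nu A$ if there are $\nu$ open disjoint graphs lying in $A$ whose degrees add up to at least $N$ at every point of $B$. Only $\nu=1,2$ will occur.

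\begin{proposition}
\label{prop-compose}
Let $\Gamma$ be an open graph lying in $V$ with $\ord\,\Gamma\leq n$ and $\deg_\Gamma\geq D$ on a closed set $B$. Let $\Gamma'$ be an open graph with $\deg_{\Gamma'}\geq(q+2)n$ on $V$.
Then there is an open graph $\Gamma''$, indexed by the pairs $(i,i')$ with labels $g_{i'}g_i$, such that $\deg_{\Gamma''}\geq qD$ on $B$ and, for each $i'$, the sets $\Gamma''_{ii'}$ are disjoint subsets of $\Gamma'_{i'}$.
\end{proposition}
{\bf Proof.} Take maps $u_i:X\lo[0,1]$ with closed supports in $\Gamma_i$ such that for every $x\in B$ at least $D$ of the numbers $u_i(g_ix)$ equal $1$.
The union $V_0$ of the supports is a closed subset of $V$. Take maps $u'_{i'}:X\lo[0,1]$ supported in $\Gamma'_{i'}$ with $\sum u'_{i'}(g_{i'}v)\geq(q+2)n$ for $v\in V_0$.

Order both index sets. For $v\in X$ lay closed intervals $J_i(v)$ of lengths $(q+2)u_i(v)$ one after another, starting from $0$.
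Do the same with intervals $J'_{i'}(v)$ of lengths $u'_{i'}(g_{i'}v)$. Let $\Gamma''_{ii'}$ be the set of the points $g_{i'}v$ such that $J'_{i'}(v)$ has positive length and lies in the interior of $J_i(v)$.
These sets are open, and for fixed $i'$ they are disjoint subsets of $\Gamma'_{i'}$.

If $u_i(v)=1$ then $J_i(v)\subset[0,(q+2)n]$ is covered by the intervals $J'_{i'}(v)$, which have length $\leq1$.
Those containing an end-point of $J_i(v)$ cover a part of $J_i(v)$ of length $\leq2$. So at least $q$ intervals of positive length lie in the interior of $J_i(v)$. Apply this to $v=g_ix$, $x\in B$.
$\black$\\

The following averaging argument turns solutions on single orbits into continuous approximate solutions.

\begin{proposition}
\label{prop-average}
Let $I$ be a finite set and consider finitely many conditions on functions $\theta_i$, $i\in I$, each of the form
$$\sum_i a_i\theta_i(h_ix)\leq a\quad\mbox{for all }x\in C,$$
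where $a_i,a\in\re$, $h_i\in G$ and $C\subset X$ is closed. Assume that for every $z\in X$ there are functions $\xi^z_i:G\lo[0,1]$ such that, for each condition,
$\sum a_i\xi^z_i(h_ig)\leq a$ whenever $gz\in C$. Then for every $\epsilon>0$ there are maps $\theta_i:X\lo[0,1]$ satisfying all the conditions with $a+\epsilon$ in place of $a$.
\end{proposition}
{\bf Proof.} Let $W\subset G$ be finite. Every $z$ has a neighborhood $U_z$ such that $wx\in C$ implies $wz\in C$ for all $x\in U_z$, $w\in W$ and all the sets $C$.
Take a finite partition of unity $\{p_z\}$ subordinate to $\{U_z\}$ and put $\Xi_i(x,g)=\sum_z p_z(x)\xi_i^z(g)$. Then $\sum a_i\Xi_i(x,h_iw)\leq a$ whenever $w\in W$ and $wx\in C$. Define
$$\theta_i(x)=\frac1{|W|}\sum_{w\in W}\Xi_i(w^{-1}x,w).$$
The number $\theta_i(h_ix)$ is the average of $\Xi_i(w^{-1}x,h_iw)$ over $w\in h_i^{-1}W$. It differs from the average over $w\in W$ by at most $|h_iW\triangle W|/|W|$.
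For $x\in C$ the latter averages satisfy the condition exactly. So a sufficiently invariant $W$ does the job.
$\black$\\

Call a map $w:X\lo[0,1]$ {\bf undecided} at $s$ if there is no neighborhood of $s$ on which $w\equiv0$ or $w\equiv1$. The shift on $[0,1]^G$ is given by $(gx)_h=x_{hg}$.

\begin{proposition}
\label{prop-ties}
Let $X$ be a closed invariant subset of $[0,1]^G$ and let $\Delta\subset\Gamma$ be a closed and an open graph. There are maps $w_i:X\lo[0,1]$, equal to $1$ on $\Delta_i$ and to $0$ outside $\Gamma_i$,
and an open disjoint graph $\Sigma$ lying in $\{x:0<x_e<1\}$, such that $\deg_\Sigma(x)$ is at least the number of $i$ for which $w_i$ is undecided at $g_ix$.
\end{proposition}
{\bf Proof.} Take a finite $R\subset G$ and $\eta>0$ such that, for every $i$, each point of $X$ whose projection to $[0,1]^R$ is $\eta$-close in the maximum norm to the projection of $\Delta_i$ belongs to $\Gamma_i$.
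Choose pairwise disjoint finite sets $T_{ih}\subset(0,1)$, $i\in I$, $h\in R$, each cutting $[0,1]$ into intervals of length $<\eta/2$.
Take $0<\rho<\eta/2$ so small that the open $2\rho$-neighborhoods $T'_{ih}$ of these sets are pairwise disjoint and lie in $(0,1)$.

For fixed $i$ the sets $T_{ih}$ cut $[0,1]^R$ into closed boxes. Let $C_i$ be the union of the boxes meeting the projection of $\Delta_i$, and put
$w_i(s)=\max\{0,1-{\rm dist}(s|_R,C_i)/\rho\}$ (and $w_i=0$ if $C_i$ is empty). Then $w_i=1$ on $\Delta_i$ and $w_i=0$ outside $\Gamma_i$. If $w_i$ is undecided at $s$ then $s_h\in T'_{ih}$ for some $h\in R$.
So the sets $\Sigma_{ih}=\{x:x_e\in T'_{ih}\}$ with labels $hg_i$ form the required graph.
$\black$\\

We now describe {\bf deferred acceptance}. Its data are maps $m:X\lo[0,1]$ and $\kappa:X\lo[0,\infty)$ and a list of pairs $(g_l,w_l)$, $1\leq l\leq p$, where $g_l\in G$ and $w_l:X\lo[0,1]$ is a map.
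Informally, a point $s$ passes the mass $m(s)$ along the list. Of the mass $P_l(s)$ that reaches position $l$, the fraction $w_l(s)$ is offered to $g_l^{-1}s$.
A point $x$ holds at most $\kappa(x)$ of the mass offered to it and prefers later positions. Mass that is not held moves on.

Formally, for a tuple $P=(P_1,\dots,P_{p+1})$ of functions $X\lo[0,1]$ put
$$Q_l(x)=\sum_{j=l}^p w_j(g_jx)P_j(g_jx),\qquad 1\leq l\leq p+1,$$
and define $H_l$, $1\leq l\leq p$, by
\begin{align*}
H_l(g_lx)&=\min\{\kappa(x),Q_l(x)\}-\min\{\kappa(x),Q_{l+1}(x)\}\\
&=\min\{w_l(g_lx)P_l(g_lx),\ (\kappa(x)-Q_{l+1}(x))^+\}.
\end{align*}
Define a new tuple $P'$ by $P'_1=m$ and $P'_{l+1}=P_l-H_l$. For $s=g_lx$ we have
$$P'_{l+1}(s)=\max\{(1-w_l(s))P_l(s),\ P_l(s)-(\kappa(x)-Q_{l+1}(x))^+\},$$
so the operation $P\mapsto P'$ is order preserving. Put $P^0=(m,0,\dots,0)$ and $P^{t+1}=(P^t)'$. The tuples $P^t$ are continuous and increase with $t$, and
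\begin{equation}
\label{eq-monotone}
P^t_{l+1}\leq P^{t+1}_{l+1}\leq P^t_l.
\end{equation}
From now on $P$ is their pointwise limit, $Q_l$ and $H_l$ refer to $P$, and $Q^t_l$ refers to $P^t$. Then $P'=P$ and the functions $Q_l$ are lower semicontinuous. Hence the sets
$$Z_l=\{x:Q_{l+1}(x)\leq\kappa(x)\},\qquad Z_0\subset Z_1\subset\dots\subset Z_p,$$
are closed.

\begin{proposition}
\label{prop-da}
{\rm (a)} We have $m=H_1+\dots+H_p+P_{p+1}$ and $\sum_lH_l(g_lx)\leq\kappa(x)$. If $H_l(g_lx)>0$ then $w_l(g_lx)>0$, $\kappa(x)>0$ and $x\in Z_l$.

{\rm (b)} If $x\in Z_{l-1}$, $s=g_lx$ and $w_l(s)=1$, then $m(s)=H_1(s)+\dots+H_j(s)$ for every $j\geq l$.

{\rm (c)} Let $C$ be a closed set missing $Z_0$. For every sufficiently large $t$ there is an open disjoint graph $\Gamma$ with labels $g_l$ such that
$m>0$, $w_l=1$ and $P^t_{p+1}=0$ on $\Gamma_l$, and
$$\deg_\Gamma(x)\geq\kappa(x)-1-|\{l:w_l\mbox{ is undecided at }g_lx\}|\quad\mbox{for }x\in C.$$
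\end{proposition}
{\bf Proof.} Part (a) follows from $P'=P$ and the two formulas for $H_l$. In (b) we have $Q_l(x)\leq\kappa(x)$, so $H_l(s)=P_l(s)$ and $P_{j+1}(s)=0$ for all $j\geq l$.

For (c), compactness gives $Q^t_1>\kappa$ on $C$ for all large $t$. Put
$$\Gamma_l=\{s\in\inte\{w_l=1\}:\ P^t_l(s)>0,\ Q^t_l(g_l^{-1}s)<\kappa(g_l^{-1}s)\}.$$
If $s\in\Gamma_l$ then $P^{t+1}_{l+1}(s)=0$. By (\ref{eq-monotone}), $m(s)>0$ and $P^t_j(s)=0$ for all $j>l$. In particular the sets $\Gamma_l$ are disjoint.
Let $x\in C$ with $\kappa(x)>0$ and let $l$ be the largest index with $Q^t_l(x)\geq\kappa(x)$. Then $Q^t_{l+1}(x)\geq\kappa(x)-1$, so at least $\kappa(x)-1$ indices $j>l$ have $w_j(g_jx)P^t_j(g_jx)>0$.
For each of them either $g_jx\in\Gamma_j$ or $w_j$ is undecided at $g_jx$.
$\black$
\end{section}

\begin{section}{A comparison theorem}

\begin{theorem}
\label{theorem-comparison}
Let $N$ be a positive integer, and let $B$ and $A$ denote a closed and an open subset of $X$.

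{\rm (i)} If $\mu_*(A)>6(N+1)\mu^*(B)$ then $NB\prec2A$. If in addition $G$ has subexponential growth then $NB\prec A$.

{\rm (ii)} If the action has small sections, then for every $c>0$ there is $\delta>0$ such that $NB\prec A$ whenever $\mu_*(A)>c$ and $\mu^*(B)<\delta$.
\end{theorem}

The proof rests on two propositions. The first takes care of all of $B$ except for a set $E$, and provides for $E$ a graph of bounded order and arbitrarily large degree.

\begin{proposition}
\label{prop-first}
Let $B$ be closed, $A$ open and $\mu_*(A)>6(N+1)\mu^*(B)$. There are a number $n$ and a finite set $K\subset G$ with the following property.
For every $D\geq 1$ there are a closed set $E$, an open set $A'\subset A$ and an open disjoint graph $\Gamma$ lying in $A\setminus A'$ such that

{\rm (1)} $\deg_\Gamma\geq N$ on $B\setminus E$;

{\rm (2)} $K^{-1}A'=X$;

{\rm (3)} some open graph $\Lambda$ with $\ord\,\Lambda\leq n$ has $\deg_\Lambda\geq D$ on $E$, and hence $\mu^*(E)\leq n/D$.

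\noindent
If $G$ has subexponential growth then $E$ can be taken empty.
\end{proposition}
{\bf Proof.} Put $d=N+1$ and choose $b>\mu^*(B)$ with $a=6db<\mu_*(A)$. By (M1) there are a map $m:X\lo[0,1]$ vanishing outside $A$ with $\int m\,d\mu>a$ for all invariant $\mu$,
and a closed neighborhood $B'$ of $B$ with $\mu^*(B')<b$. Take a map $\kappa:X\lo[0,d]$ equal to $d$ on $B$ and to $0$ outside $B'$.
By (M2) there are a finite symmetric $F\subset G$ and then a finite $K\subset G$ such that for all $x$
\begin{align}
\sum_{g\in F}m(gx)&>a|F|,& |\{g\in F:gx\in B'\}|&<b|F|,\label{eq-F}\\
\sum_{h\in K}m(hx)&>a|K|,& |\{h\in FK:hx\in B'\}|&<2b|K|.\label{eq-K}
\end{align}
Put $n=|F^2|$. Given $D$, take $L$ with $2^L\geq D$. Run deferred acceptance with all $w_l\equiv1$ and with the list made of $L$ consecutive enumerations of $F$.
Put $E_j=B'\cap Z_{j|F|}$ for $0\leq j\leq L$.

We claim that for $j<L$ and every open $V\supset E_{j+1}$ there is an open graph lying in $V$, with labels in $F^2$, of order $\leq n$ and of degree $\geq4n$ on $E_j$.
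Let $l$ range over $1,\dots,(j+1)|F|$. For $h\in F^2$ and $y\in X$ put
$$\xi_h(y)=\frac{1}{db|F|}\ 1_{E_j}(h^{-1}y)\sum_{l:\ g_lh\in F}H_l(g_ly).$$
By Proposition \ref{prop-da}(a), $\xi_h$ vanishes outside $E_{j+1}$. For fixed $l$ the elements $h$ that contribute have the form $g_l^{-1}g$ with $g\in F$ and $g^{-1}g_ly\in B'$.
By (\ref{eq-F}) there are fewer than $b|F|$ of them. Since $\sum_lH_l(g_ly)\leq d$, we get $\sum_h\xi_h(y)\leq1$.
Now let $x\in E_j$. Every $g\in F$ occurs in the $(j+1)$-st enumeration, so $m(gx)=\sum_lH_l(gx)$ by Proposition \ref{prop-da}(b). Hence
$$\sum_h\xi_h(hx)=\frac1{db|F|}\sum_{g\in F}\sum_lH_l(gx)>\frac{a}{db}=6.$$
Apply Proposition \ref{prop-average} with $\xi_h^z(g)=\xi_h(gz)$ and $\epsilon<1/n$. We obtain maps $\theta_h:X\lo[0,1]$ such that $\sum\theta_h\leq1+\epsilon$ on $X$,
$\sum\theta_h\leq\epsilon$ on $X\setminus V$, and $\sum\theta_h(hx)\geq6-\epsilon$ for $x\in E_j$.
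Consider the graph formed by the sets $\{\theta_h>r/n\}$ with labels $h$, where $h\in F^2$ and $1\leq r\leq n$. It lies in $V$. Its order is at most $n(1+\epsilon)<n+1$, and its degree on $E_j$ is at least
$n(6-\epsilon)-n\geq4n$. This proves the claim.

Put $V_L=X$. Going down from $j=L-1$ to $j=0$, use the claim to find an open graph of order $\leq n$ lying in $V_{j+1}$ whose degree is $\geq4n$ on an open neighborhood $V_j$ of $E_j$.
Let $E\subset V_0$ be a closed neighborhood of $E_0$. Compose these $L$ graphs by Proposition \ref{prop-compose} with $q=2$, beginning with $j=0$.
The result is an open graph $\Lambda$ with labels in $F^{2L}$, of order $\leq n$ and of degree $\geq2^L$ on $E$.
For an invariant $\mu$ we have $\int\deg_\Lambda d\mu=\sum\mu(\Lambda_i)\leq n$, and (3) follows.
Note also that $\deg_\Lambda\leq n|F^{2L}|$ everywhere. If $G$ has subexponential growth this is less than $2^L$ for large $L$, and then $E$ is empty.

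By Proposition \ref{prop-da}(a) and (\ref{eq-K}), for every $x$
$$\sum_{h\in K}P_{p+1}(hx)\geq\sum_{h\in K}m(hx)-\sum_{h\in FK}\kappa(hx)>(a-2db)|K|>0.$$
By compactness $A'=\{P^t_{p+1}>0\}$ satisfies (2) for all large $t$, and $A'\subset A$ by (\ref{eq-monotone}). The closed set $B\setminus\inte E$ misses $Z_0$, so Proposition \ref{prop-da}(c) provides $\Gamma$.
$\black$\\

The second proposition turns a graph of bounded order and large degree into two disjoint graphs.

\begin{proposition}
\label{prop-second}
For all $n$ and $N$ there is $D$ with the following property. Let $X$ be a closed invariant subset of $[0,1]^G$ and let $\Lambda$ be an open graph lying in $A'$ with $\ord\,\Lambda\leq n$ and $\deg_\Lambda\geq D$ on a closed set $E$.
Then there are two open disjoint graphs, one lying in $A'$ and the other in $\{x:0<x_e<1\}$, whose degrees add up to at least $N$ on $E$.
\end{proposition}
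{\bf Proof.} Put $d=N+1$, $D_r=1+2rn(nd+1)$ and $D=D_n$. Let $I$ be the index set of $\Lambda$.

For a graph $\Theta\subset\Lambda$ and $x\in X$ we lift $\Theta$ to $G$ by drawing an edge from $a\in G$ to $g_ia$ for every $i$ with $g_iax\in\Theta_i$.
A pair $(S,T)$ of finite subsets of $G$ is called an {\bf $r$-cluster} of $\Theta$ at $x$ if each element of $T$ receives at least $r$ edges from $S$ and each element of $S$ sends more than $rd$ edges to $T$.
Let $O_{r,\ell}(\Theta)$ be the set of the points $x$ at which there is an $r$-cluster with $e\in S$ and $|S|\leq\ell$. This set is open if $\Theta$ is open.
If $(S,T)$ is an $r$-cluster at $x$ and $a\in S$, then $(Sa^{-1},Ta^{-1})$ is an $r$-cluster at $ax$, so $ax\in O_{r,|S|}(\Theta)$.

{\bf Step 1.} We find a number $\ell$, open graphs $\Lambda=\Lambda^n\supset\dots\supset\Lambda^0$ with $\ord\,\Lambda^r\leq r$, and closed graphs $\Delta^r\subset\Lambda^r$, such that
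\begin{equation}
\label{eq-clusters}
E\subset O_{1,\ell}(\Delta^1)\cup\dots\cup O_{n,\ell}(\Delta^n).
\end{equation}
Along the way we construct closed sets $E_r$ with $\deg_{\Lambda^r}\geq D_r$ on $E_r$, starting from $E_n=E$.
Given $\Lambda^r$ and $E_r$, $r\geq1$, choose closed graphs $\Theta$ and $\Delta^r$ such that $\Theta\subset\inte\Delta^r$, $\Delta^r\subset\Lambda^r$ and $\deg_{\inte\Theta}\geq D_r$ on $E_r$.
Let $O=\bigcup_\ell O_{r,\ell}(\inte\Delta^r)$.

Fix $z\in X$ and lift $\Theta$ to $G$. Call an element of $G$ full if it receives $r$ edges. We claim that one can select an edge into each full element
so that every $a$ with $az\notin O$ sends at most $rd$ selected edges. By compactness it suffices to do this for a finite set $T$ of full elements, and we use induction on $|T|$.
Let $S$ be the set of the elements sending an edge to $T$. Suppose that some $a\in S$ sends at most $rd$ edges to $T$. Select an edge from $a$ for each element of $T$ that receives one, and apply the induction hypothesis to the rest of $T$, which receives no edge from $a$.
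If there is no such $a$ then $(S,T)$ is an $r$-cluster. In this case $az\in O$ for all $a\in S$ and any selection will do. This proves the claim.

Apply Proposition \ref{prop-average} with $\epsilon=1/2$, taking $\xi^z_i(g)=1$ if the edge with index $i$ into $g$ is selected and $\xi^z_i(g)=0$ otherwise. We get maps $\theta_i:X\lo[0,1]$ such that
$$\sum_{i\in I'}\theta_i\geq\frac12\ \mbox{ on }\bigcap_{i\in I'}\Theta_i\ \mbox{ whenever }|I'|=r,\qquad \sum_{i\in I}\theta_i(g_ix)\leq rd+\frac12\ \mbox{ for }x\notin O.$$
Put $\Lambda_i^{r-1}=\inte\Theta_i\cap\{\theta_i<1/(2r)\}$. The first inequality gives $\ord\,\Lambda^{r-1}\leq r-1$. The second gives $\deg_{\Lambda^{r-1}}\geq D_r-2r(rd+1)\geq D_{r-1}$ on $E_r\setminus O$.
Thus the closed set $E_r\cap\{\deg_{\Lambda^{r-1}}<D_{r-1}\}$ is contained in $O$, and hence in some $O_{r,\ell_r}(\inte\Delta^r)$. Put $E_{r-1}=E_r\setminus O_{r,\ell_r}(\inte\Delta^r)$.
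Since $\Lambda^0$ has no edges and $D_0=1$, the set $E_0$ is empty. So (\ref{eq-clusters}) holds with $\ell=\max\ell_r$.

{\bf Step 2.} Form a list consisting of the stages $r=1,\dots,n$, in this order, where each stage is made of $\ell$ consecutive enumerations of $I$.
To a position $l$ of stage $r$ at which $i\in I$ is listed assign the label $g_i$, now also denoted by $g_l$, and the pair of sets $\Delta^r_i\subset\Lambda^r_i$.
Apply Proposition \ref{prop-ties} to all these pairs at once, with the positions as indices, to get maps $w_l$ and a graph $\Sigma$. Run deferred acceptance with this list, $m\equiv1$ and $\kappa\equiv d$.

It suffices to show that $E$ misses $Z_0$. Indeed, Proposition \ref{prop-da}(c) then gives an open disjoint graph $\Gamma$ lying in $A'$ with $\deg_\Gamma+\deg_\Sigma\geq d-1=N$ on $E$.

Suppose that $x\in E\cap Z_0$. By (\ref{eq-clusters}) there is an $r$-cluster $(S,T)$ of $\Delta^r$ at $x$ with $e\in S$ and $|S|\leq\ell$.
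For $0\leq j\leq\ell$ let $l_j$ be the number of positions in the stages before $r$ and in the first $j$ enumerations of stage $r$. Put $S_j=\{a\in S:ax\in Z_{l_j}\}$.
These $\ell+1$ sets increase and contain $e$, so $S_j=S_{j+1}$ for some $j<\ell$.
Let $T'$ be the set of the elements of $T$ receiving an edge from $S_j$. Since $\ord\,\Delta^r\leq r$ and every element of $S_j$ sends more than $rd$ edges to $T'$, we have $|T'|>d|S_j|$.

Let $h\in T'$ and take an edge to $h$ from some $a\in S_j$. Its index is listed at a position $l$ with $l_j<l\leq l_{j+1}$, and $w_l(hx)=1$. By Proposition \ref{prop-da}(b),
$$\sum_{l\leq l_{j+1}}H_l(hx)=1.$$
Consider any $l\leq l_{j+1}$ with $H_l(hx)>0$ and let $i$ be the index listed at $l$. Then $w_l(hx)>0$, so $hx\in\Lambda^r_i$.
But $\ord\,\Lambda^r\leq r$, and $h$ already receives $r$ edges of $\Delta^r$ from $S$. So $i$ is the index of one of these edges, and $g_l^{-1}h\in S$.
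By Proposition \ref{prop-da}(a), $g_l^{-1}h\in S_{j+1}=S_j$. Summing over $h\in T'$ we get
$$|T'|\leq\sum_{a\in S_j}\sum_lH_l(g_lax)\leq d|S_j|,$$
a contradiction.
$\black$\\

\noindent
{\bf Proof of Theorem \ref{theorem-comparison}.} (i) The case of subexponential growth is contained in Proposition \ref{prop-first}.

For a general $G$ we first treat the special case where $B\subset A$ and $\mu_*(A\setminus B)>6(N+1)\mu^*(B)$. Take a map $y:X\lo[0,1]$ with $y^{-1}(1)=B$ and $y^{-1}(0)=X\setminus A$, and let $Y=y^G(X)\subset[0,1]^G$.
The subsets $B_Y=\{x_e=1\}$ and $A_Y=\{0<x_e<1\}$ of $Y$ have preimages $B$ and $A\setminus B$. By (M3), Proposition \ref{prop-first} applies to them and gives $n$ and $K$.
Take $D$ from Proposition \ref{prop-second} for $n|K|$ and $N$, and then $E,A',\Gamma,\Lambda$ from Proposition \ref{prop-first}.
The sets $g\Lambda_i\cap A'$ with labels $gg_i$, $g\in K$, form an open graph lying in $A'$, of order $\leq n|K|$ and of degree $\geq D$ on $E$.
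Proposition \ref{prop-second} gives two open disjoint graphs, lying in $A'$ and in $A_Y$, of total degree $\geq N$ on $E$. The first one together with $\Gamma$ is still disjoint.
Thus $NB_Y\prec2A_Y$, and taking preimages we get $NB\prec2A$.

Now let $B$ and $A$ be arbitrary sets as in (i). Apply Proposition \ref{prop-first} to them in $X$, and put $N_1=(N+2)|K|$. Let $E,A',\Gamma$ correspond to a large $D$.
Take a closed $A_1\subset A'$ with $K^{-1}A_1=X$ and put $B_1=KE\cap A_1$. We have $\mu^*(B_1)\leq n|K|/D$ and $\mu_*(A')\geq1/|K|$, while $n$, $K$ and $N_1$ do not depend on $D$.
So for large $D$ the special case gives $N_1B_1\prec2A'$. The two graphs involved have total degree $\geq N_1$ on an open neighborhood $V$ of $B_1$.
The graph made of $|K|$ copies of $V$ labelled by the elements of $K$ has order $\leq|K|$ and degree $\geq1$ on $E$. Composing it with the union of the two graphs by Proposition \ref{prop-compose}, with $q=N$, we get $NE\prec2A'$.
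Adding $\Gamma$ to one of the resulting graphs gives $NB\prec2A$.

(ii) Take an open set $O$ meeting every orbit with $\mu^*(O)<c/42$. Finitely many translates of $O$ cover $X$, so $\mu_*(O)>0$. By (M1), $O$ contains a closed set $B_0$ with $b_0=\mu_*(B_0)>0$. Put $\delta=b_0/(12(N+1))$.

Let $\mu_*(A)>c$ and $\mu^*(B)<\delta$. Apply Proposition \ref{prop-first} to $B_0$ and $A$, with $6$ in place of $N$ and with $D$ so large that $\mu^*(E)\leq b_0/2$.
We get an open disjoint graph $\Gamma'$ lying in $A$ such that the open set $A_0=\{\deg_{\Gamma'}\geq6\}$ has $\mu_*(A_0)\geq b_0/2$.
By (i) there is an open graph of order $\leq2$ lying in $A_0$ with degree $\geq N$ on $B$. Composing it with $\Gamma'$ by Proposition \ref{prop-compose}, with $n=2$ and $q=1$, we get $NB\prec A$.
$\black$
\end{section}

\begin{section}{Proof of Theorem \ref{theorem-main}}
If $X$ is finite then almost every $f$ is injective, and an infinite minimal system has small sections. So in (ii) we may assume that the action has small sections or that $G$ has subexponential growth.
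We prove both parts together. Put $\nu=2$ for (i) and $\nu=1$ for (ii), and let $k'=k+\nu-1$. We consider maps $f=(f_1,\dots,f_{k'}):X\lo\D^{k'}$ with the maximum metric on $\D^{k'}$.
Fix $d$ with $\ddim X<d<k$ and $c$ with $0<c<1-d/k$.

For every $\beta>0$ there is a finite open cover $\cal V$ with $\mesh{\cal V}<\beta$ and $\int(\ord_x{\cal V}-1)\,d\mu<d$ for all invariant $\mu$.
Proposition \ref{prop-ostrand} gives collections ${\cal O}_1,\dots,{\cal O}_{k'}$ of disjoint open sets of diameter $<\beta$. Let $A_j$ be the union of ${\cal O}_j$, and let $A$ be the open set of the points lying in at least $\nu$ of the sets $A_j$.
A point $x\notin A$ is missed by at least $k$ collections, so $\ord_x{\cal V}-1\geq k$. Hence
\begin{equation}
\label{eq-free}
\mu_*(A)\geq1-d/k>c.
\end{equation}

Fix $\epsilon>0$. Let $B(f)$ be the set of the points whose fiber under $f^G$ has diameter $\geq\epsilon$. By compactness the set of the pairs $(f,x)$ with $x\in B(f)$ is closed.
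So $B(f)$ is closed, and for every open $U$ the maps $f$ with $B(f)\subset U$ form an open set.
By the Baire theorem it suffices to show that, for every $\epsilon$, the maps with $B(f)=\emptyset$ are dense.

{\bf Step 1.} For almost every $f$ we have $\mu^*(B(f))=0$.

For $\eta>0$ let $U_\eta(f)=\{x:\diam f^{-1}(f(x))<\eta\}$. This set is open, and a closed subset of $U_\eta(f)$ is contained in $U_\eta(\psi)$ for all $\psi$ close to $f$.
By (M1) the maps with $\mu_*(U_\eta(f))>c$ form an open set. This set is also dense. Indeed, given $f$ and $\alpha>0$, take $\beta<\eta$ as in Proposition \ref{prop-dendrite} for all the maps $f_j$, and take collections ${\cal O}_j$ for this $\beta$.
By (\ref{eq-free}) and (M1) their elements can be shrunk to closed sets whose union $C$ has $\mu_*(C)>c$.
Proposition \ref{prop-dendrite} gives a map $\psi$, $\alpha$-close to $f$, with $C\subset U_\eta(\psi)$.

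Thus for almost every $f$ the set $X_0=\bigcap_nU_{1/n}(f)$ has $\mu_*(X_0)\geq c$. If the invariant set $X\setminus GX_0$ had positive measure for some invariant measure, the normalized restriction would be an invariant measure vanishing on $X_0$.
So $\mu^*(X\setminus GX_0)=0$. The fibers of $f^G$ through the points of $GX_0$ are singletons, and Step 1 follows.

{\bf Step 2.} Every $f$ with $\mu^*(B(f))=0$ can be approximated by maps $\psi$ with $B(\psi)=\emptyset$.

Take a finite open cover $\cal U$ of $X$ with $\mesh{\cal U}<\epsilon$ and put $N=|{\cal U}|$. By Theorem \ref{theorem-comparison} there is $\delta>0$ such that $NB\prec\nu A$ for every closed $B$ with $\mu^*(B)<\delta$ and every open $A$ with $\mu_*(A)>c$.
Take a closed neighborhood $B$ of $B(f)$ with $\mu^*(B)<\delta$. Let $\alpha>0$ be so small that $B(\psi)\subset B$ for every $\psi$ that is $\alpha$-close to $f$.
Take $\beta$ from Proposition \ref{prop-dendrite} for $\alpha$ and all the maps $f_j$, and take ${\cal O}_j$, $A_j$ and $A$ for this $\beta$.
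By (\ref{eq-free}) there are open disjoint graphs $\Gamma^1,\dots,\Gamma^\nu$ lying in $A$ of total degree $\geq N$ on $B$. Let $I$ be the disjoint union of their index sets.

We need open sets $A_j^\tau\subset A_j$, $1\leq\tau\leq\nu$, that are disjoint for each fixed $j$ and cover $A$ for each fixed $\tau$. For $\nu=1$ take $A_j^1=A_j$.
For $\nu=2$ take maps $y_j:X\lo[0,1]$ with $\{y_j>0\}=A_j$. Call $S\subset\{1,\dots,k'\}$ leading at $x$ if $|S|\geq2$ and $\min_{j\in S}y_j(x)>\max_{j\notin S}y_j(x)$, where the maximum over the empty set is $0$.
Let $A_j^1$ (respectively $A^2_j$) be the set of the points having a leading set whose least (respectively greatest) element is $j$. These are open subsets of $A_j$.
At $x\in A$ the set $\{j:x\in A_j\}$ is leading. Any two leading sets at the same point are nested and have at least two elements, so $A^1_j\cap A^2_j=\emptyset$.

Apply Proposition \ref{prop-ostrand} to $\cal U$ to get collections ${\cal F}_i$, $i\in I$, of disjoint open sets of diameter $<\epsilon$ such that every point is missed by at most $N-1$ of them. For each $j$ consider the open sets
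$$\Omega=O\cap A_j^\tau\cap\Gamma^\tau_i\cap g_iV,$$
where $O\in{\cal O}_j$, $1\leq\tau\leq\nu$, $i$ is an index of $\Gamma^\tau$ and $V\in{\cal F}_i$. For fixed $j$ these sets are disjoint and have diameter $<\beta$.

The sets $g_i^{-1}\Omega$, taken for all $j$, cover $B$. Indeed, for $x\in B$ there are at least $N$ indices $i$ with $g_ix\in\Gamma^\tau_i$, and for one of them ${\cal F}_i$ covers $x$.
Since $g_ix\in A$, the point $g_ix$ also lies in some $A_j^\tau$ and in some $O\in{\cal O}_j$.

Shrink each $\Omega$ to a closed set $C\subset\Omega$ so that the sets $g_i^{-1}C$ still cover $B$. By Proposition \ref{prop-dendrite} there is a map $\psi=(\psi_1,\dots,\psi_{k'})$, $\alpha$-close to $f$, such that each non-empty set $C$ constructed for $j$ is a fiber of $\psi_j$.
Let $x\in B$, say $g_ix\in C$. If $\psi^G(x')=\psi^G(x)$ then $g_ix'\in C\subset g_iV$. So the fiber of $\psi^G$ through $x$ lies in $V$ and has diameter $<\epsilon$.
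Thus $B(\psi)$ misses $B$. Since $B(\psi)\subset B$, we get $B(\psi)=\emptyset$, and the theorem is proved.
$\black$
\end{section}

\end{document}
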